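\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator\vol{vol}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\ev{ev}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\w{\wedge}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{The Singer conjecture for Gromov--Thurston\\and convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Singer conjecture for every closed $p$-manifold whose universal cover admits a spacelike immersion into some $\R^{p,q}$, equivariant under a linear isometric action. The proof rests on a vanishing theorem for spinor-valued forms, and requires no curvature hypothesis. In particular the conjecture holds for Gromov--Thurston manifolds, in all dimensions and for all branching degrees, and for all closed convex real projective manifolds. For the latter this also determines the sign of the Euler characteristic. A third application concerns right-angled Coxeter groups.
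\end{abstract}

\section{Introduction}\label{s:intro}
Our subject is the $L^2$-cohomology of closed aspherical manifolds. We first describe the problem, then a related setting in calibrated geometry.

\paragraph{The Singer conjecture.}
Let $B^p$ be a closed aspherical manifold and let $b_k^{(2)}(B)$ be the $L^2$-Betti numbers of its universal cover. The Singer conjecture states that
$$b_k^{(2)}(B)=0\qquad\text{for } k\neq p/2.$$
Since $\chi(B)=\sum(-1)^kb_k^{(2)}(B)$, for even $p$ it implies the inequality $(-1)^{p/2}\chi(B)\geq0$ conjectured by Hopf and Thurston. It is known for locally symmetric spaces and, by Gromov \cite{Gromov}, for K\"ahler hyperbolic manifolds; see \cite[Chapter 11]{Lueck}. Two classical families lie just beyond these cases.
\begin{enumerate}[$\bullet$]
\item The branched covers of hyperbolic manifolds introduced by Gromov and Thurston \cite{GT}. Avramidi, Okun and Schreve \cite{AOS1} proved the conjecture for such covers when the degree is not divisible by any of finitely many primes, which depend on the base and on the branch locus. The remaining degrees were left open.
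\item Closed convex real projective manifolds \cite{Benoist}. Many of these are not homotopy equivalent to a locally symmetric space, and their fundamental groups need not be word-hyperbolic. To our knowledge, even the sign of the Euler characteristic was unknown for this class.
\end{enumerate}

\paragraph{Second variations in the presence of torsion.}
Pacini and Raffero \cite{PR} compute the second variation of the volume of a coassociative submanifold for a closed $G_2$ structure which need not be parallel. They differentiate the Harvey--Lawson identity \cite{HL} instead of rearranging curvature terms. The integrand then splits into two parts: one comes from the calibration and is handled by exterior calculus, and the other is the square of a first order operator.

Their Extremally Ricci-Pinched examples have flat coassociative fibres. Closed $G_2$ structures of this kind are encoded by spacelike immersions of $3$-manifolds into $\R^{3,3}$ \cite{Baraglia,Ball}, and for them a similar splitting is an identity for sections of a flat spinor bundle. We prove a vanishing theorem for spacelike immersions of $p$-manifolds into any $\R^{p,q}$, and for spinor-valued forms below the middle degree. One step, Proposition \ref{prop:secvar}, is analogous to this identity.

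\medskip

We call such an equivariant immersion a \emph{spacelike structure}, see Definition \ref{def:spacelike}. Our main result, Theorem \ref{thm:singer}, and its applications can be summarized as follows.

\begin{thm*}
Every closed manifold with a spacelike structure is aspherical and satisfies the Singer conjecture. The conjecture holds, in every dimension, for:
\begin{enumerate}[1.]
\item Gromov--Thurston manifolds (Definition \ref{def:GT}), of any branching degree;
\item closed properly convex real projective manifolds;
\item right-angled Coxeter groups whose nerve is obtained from the boundary of a cross-polytope by any sequence of edge subdivisions.
\end{enumerate}
\end{thm*}

Two features of the proof deserve mention.
\begin{enumerate}[1.]
\item Neither the curvature of $B$ nor the second fundamental form of the immersion appears. The hypothesis is an open first order condition, which we can verify by folding piecewise geodesic objects and then smoothing them.
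\item The analysis takes place on compact manifolds, with coefficients in a non-unitary flat bundle. We pass to ordinary $L^2$-Betti numbers via two theorems on sofic groups, due to Jaikin-Zapirain \cite{Jaikin} and to Boschheidgen and Jaikin-Zapirain \cite{BJ}.
\end{enumerate}

Section \ref{s:spacelike} introduces spacelike structures, Section \ref{s:second} proves the variation formula and Section \ref{s:cohomology} derives the vanishing theorems. Each of the final three sections treats one of the above families.

\paragraph{Attributions.}
In the torsion-free case, the second variation formulae of $G_2$ geometry go back to McLean \cite{McLean}. Using an exact Lefschetz operator to kill cohomology is Gromov's idea \cite{Gromov}. The Lefschetz decomposition of spinor-valued forms appears in \cite{Slupinski}, and the search for a representative on which a Hodge--Riemann form is pointwise definite is familiar from \cite{DN}. For hyperbolic manifolds with their standard holonomy, the vanishing of cohomology with spinor coefficients is classical \cite{BW}. The folding used in Section \ref{s:GT} is due to Monclair, Schlenker and Tholozan \cite{MST}. Further sources are indicated where they are used.

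\section{Spacelike structures}\label{s:spacelike}
Write vectors of $E\coloneqq\R^{p,q}$ as $v=(v',v'')\in\R^p\times\R^q$, and set
$$\la v,v\ra=|v'|^2-|v''|^2,\qquad \|v\|^2=|v'|^2+|v''|^2.$$
Let $B$ be a closed connected topological $p$-manifold, with universal cover $\tilde B$ and fundamental group $\Gamma$.

\begin{definition}\label{def:spacelike}
A \emph{spacelike structure} on $B$ consists of a homomorphism $\rho:\Gamma\to\mathrm O(p,q)$, for some $q$, and a continuous, locally injective, $\rho$-equivariant map $h:\tilde B\to E$ with the following property: each point has a neighbourhood on which, for some $c>0$,
$$\la h(x)-h(y),h(x)-h(y)\ra\geq c\,\|h(x)-h(y)\|^2.$$
\end{definition}

This local condition is invariant under isometries of $E$. By invariance of domain, it means that $h$ maps small open sets homeomorphically onto graphs, over open subsets of $\R^p$, of maps with Lipschitz constant less than $1$. A smooth immersion satisfies it if and only if $\la dh,dh\ra$ is positive definite. It is essential that $\dim B$ equals the number of positive directions of $E$.

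The next fact is well known.

\begin{lem}\label{l:graph}
The component $h':\tilde B\to\R^p$ is a homeomorphism. In particular $B$ is aspherical and $\rho$ is injective.
\end{lem}
\begin{proof}
The map $h'$ is a local homeomorphism. For paths in $\tilde B$ whose image under $h$ is Lipschitz, measure length using $\la\cdot,\cdot\ra$. This length is locally comparable to the Euclidean length of the image under $h'$, and never exceeds it. The resulting distance is $\Gamma$-invariant and induces the topology of $\tilde B$, so it is complete because $B$ is compact. A partial lift of a segment of $\R^p$ has finite length, hence it extends. Thus $h'$ lifts all segments and, by Hadamard's argument, it is a homeomorphism. Finally $h$ is injective and $\Gamma$ acts freely, so $\rho$ is injective.
\end{proof}

Let $G$ be the identity component of the spin group, inside the Clifford algebra of $E$ with relations $v^2=\la v,v\ra$. It is a linear group. It maps onto $\mathrm{SO}_0(p,q)$ with kernel contained in $\{\pm1\}$.

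We call a spacelike structure \emph{normalized} if $B$ is smooth, $h$ is a smooth immersion with $\la h,h\ra=-1$, and $\rho$ is given with a lift to $G$, again denoted $\rho$. Finite covers of $B$ inherit normalized structures.

\begin{prop}\label{prop:normalize}
If $B$ has a spacelike structure, then some finite cover of $B$, with a suitable smooth structure, has a normalized one.
\end{prop}
\begin{proof}
We arrange the three conditions in turn.
\begin{enumerate}[1.]
\item By Lemma \ref{l:graph}, $h(\tilde B)$ is the graph of a map $f:\R^p\to\R^q$, and on each compact set $|df|$ is essentially bounded by a constant less than $1$. Call $x\in\tilde B$ regular if $h(\tilde B)$ is a smooth submanifold near $h(x)$. The tangent plane is then positive definite, so this is equivalent to smoothness of $f$ near $h'(x)$. The set of regular points is $\Gamma$-invariant.

Let $K\subset U\subset\tilde B$, with $K$ compact and $U$ open and disjoint from its other translates. Choose a cut-off function $0\leq\zeta\leq1$, compactly supported in $h'(U)$ and equal to $1$ near $h'(K)$. Let $f_\epsilon$ be a mollification of $f$ and set $\hat f\coloneqq f+\zeta(f_\epsilon-f)$. Then
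$$d\hat f=(1-\zeta)\,df+\zeta\,df_\epsilon+(f_\epsilon-f)\,d\zeta,$$
so for small $\epsilon$ the local Lipschitz constants of $\hat f$ are less than $1$. Replace $h$ by $(h',\hat f\circ h')$ on $U$, and equivariantly on the translates of $U$. This is a new spacelike structure. Regular points remain regular, and the points of $K$ become regular.

After finitely many steps all points are regular. Then $\Gamma$ acts smoothly on the graph, which defines a smooth structure on $B$ for which $h$ is an immersion.

\item For large $r$, consider $\hat h\coloneqq r^{-1}\big(h,\sqrt{r^2+\la h,h\ra}\big)\in\R^{p,q+1}$, where $\Gamma$ acts trivially on the last coordinate. Then $\la\hat h,\hat h\ra=-1$ and
$$r^2\la d\hat h,d\hat h\ra=\la dh,dh\ra-\frac{\la h,dh\ra^2}{r^2+\la h,h\ra}.$$
All terms descend to the compact manifold $B$, so this is positive definite for large $r$.

\item After passing to a finite cover, $\rho(\Gamma)$ lies in the identity component of the orthogonal group. Its preimage in $G$ is finitely generated and linear, hence residually finite by Malcev's theorem. It thus has a finite index subgroup not containing $-1$. This subgroup projects isomorphically onto a finite index subgroup of $\rho(\Gamma)\cong\Gamma$.\qedhere
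\end{enumerate}
\end{proof}

\section{Second variation formulae}\label{s:second}
We first describe the model case. It is not needed in the proofs.

\paragraph{The $\mathbf{G_2}$ setting.}
Identify $\R^{3,3}$ with $\Lambda^2(\R^4)^*$, and let $B^3$ have a smooth spacelike structure with holonomy in $\mathrm{SL}(4,\R)$. We may view $h$ as a $2$-form on the total space of the associated flat $\R^4$-bundle. For a suitable orientation, $\phi\coloneqq\vol_B+dh$ is a closed $G_2$ structure with coassociative fibres \cite{Baraglia}. It generally has torsion.

The zero section is calibrated by $\phi$. Let $Z$ be a section and let $f(t)\vol_B$ be the volume form of the graph of $tZ$. On the tangent planes of the graph, the Harvey--Lawson identity reads $f^2=\phi^2+|\mathcal A|^2$, where $\mathcal A$ is the associator. Differentiating twice, as is done in \cite{PR} for the dual calibration, gives
\begin{equation}\label{eq:model}
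|dZ|^2\vol_B=f''(0)\vol_B=dh(dZ\w dZ)+|\mathcal A_Z|^2\vol_B.
\end{equation}
The first term on the right is an indefinite quadratic form in $dZ$, and it is exact. The second is, up to a constant, the square of the component of $dZ$ in the negative subspace of that form. These two properties also appear in Proposition \ref{prop:secvar}.

\paragraph{A Hodge--Riemann algebra.}
Set $R\coloneqq\R[a_1,\dots,a_p]/(a_1^2,\dots,a_p^2)$, graded by degree, and $L\coloneqq a_1+\dots+a_p$. Let $\ev:R\to\R$ be the coefficient of $a_1\cdots a_p$. This is the cohomology ring of $(\C\mathbb P^1)^p$ with a K\"ahler class, so it satisfies the hard Lefschetz theorem and the Hodge--Riemann relations.

Explicitly, let $P^j\coloneqq R^j\cap\ker L^{p-2j+1}$ be the space of primitive elements. For $2k\leq p$ the decomposition $R^k=\bigoplus_{j\leq k}L^{k-j}P^j$ is orthogonal for the form
$$Q_k(f,g)\coloneqq(-1)^k\ev(L^{p-2k}fg),$$
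which is definite of sign $(-1)^{k-j}$ on the $j$-th summand. Collecting summands of equal sign gives $R^k=R^k_+\oplus R^k_-$. Notice that $R^0_-=0$ and that, for $2k+2\leq p$,
\begin{equation}\label{eq:Liso}
L:R^k_+\to R^{k+1}_-\ \text{ is bijective},\qquad Q_{k+1}(Lf,Lg)=-Q_k(f,g).
\end{equation}

\begin{lem}\label{l:bound}
Assume $m\coloneqq p-2k\geq1$. Then $|\ev(L^{m-1}a_1f^2)|\leq\frac1m\,Q_k(f,f)$ for all $f\in R^k_+$.
\end{lem}
\begin{proof}
Let $R'$ be the subalgebra generated by $a_2,\dots,a_p$ and set $L'\coloneqq L-a_1$. With respect to its Poincar\'e pairing, $R'$ is an orthogonal sum of strings $\R[L']u$, where $u$ is primitive in $R'$. If $u$ has degree $j$ and $r\coloneqq p-1-2j$, then $(L')^{r+1}u=0$ and $c\coloneqq\ev(a_1(L')^ru^2)\neq0$.

It follows that $R$ is the orthogonal sum of the subspaces $\R[L',a_1]u$, which are stable under $L$ and $a_1$. Each is generated under $L$ by $u$ and $v\coloneqq(L'-ra_1)u$. Both are primitive in $R$, since $L^{r+2}u=0$ and $L^rv=0$. Hence $R^k_+$ has a basis with one element $f$ for each string with $j\leq k$, and this basis is orthogonal for both quadratic forms in the statement. There are two cases.
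\begin{enumerate}[1.]
\item If $k-j$ is even then $f=L^{k-j}u$. We find $\ev(L^{m-1}a_1f^2)=c$ and $\ev(L^mf^2)=\ev(L^{r+1}u^2)=(r+1)c$.
\item If $k-j$ is odd then $r\geq2$ and $f=L^{k-j-1}v$. We find $\ev(L^{m-1}a_1f^2)=c$ and $\ev(L^mf^2)=\ev(L^{r-1}v^2)=(r-1)c-2rc=-(r+1)c$.
\end{enumerate}
In both cases the ratio has absolute value $1/(p-2j)\leq1/m$.
\end{proof}

\paragraph{Spinor-valued forms.}
Let $S\neq0$ be a finite-dimensional complex module over the Clifford algebra of $E$, with Clifford multiplication $\gamma$. Averaging over the finite group generated by the standard basis of $E$ gives a positive Hermitian product $(\cdot,\cdot)_0$ for which $\gamma(v)$ is self-adjoint if $v\in\R^p$ and skew-adjoint if $v\in\R^q$.

Orient every positive definite $p$-plane $\Pi\subset E$ by projecting it to $\R^p$. Set $\omega_\Pi\coloneqq\gamma(e_1)\cdots\gamma(e_p)$, for any oriented orthonormal basis of $\Pi$. Define a sesquilinear form on $S$ by $b(s,t)\coloneqq(\omega_{\R^p}^{-1}s,t)_0$. Checking on the standard basis, we see that
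\begin{equation}\label{eq:b}
b(\gamma(v)s,t)=(-1)^{p-1}b(s,\gamma(v)t),\qquad v\in E.
\end{equation}
Thus $\gamma(v)\gamma(w)$ is $b$-skew for $v\perp w$, so $b$ is $G$-invariant. Since $G$ acts transitively on positive definite $p$-planes,
$$(s,t)_\Pi\coloneqq b(\omega_\Pi s,t)$$
is a positive Hermitian product for every $\Pi$. With respect to it, $\gamma(v)$ is self-adjoint for $v\in\Pi$ and skew-adjoint for $v\perp\Pi$.

For the rest of this section $B$ has a normalized spacelike structure. It is then an oriented Riemannian manifold. Let $\mathcal S$ be the flat bundle with fibre $S$ defined by $\rho$. Set $\Lambda^k\coloneqq\Lambda^kT^*B\otimes\mathcal S$, denote its smooth sections by $\Omega^k$, and let $d$ be the flat differential.

Fix a point and an oriented orthonormal basis $e_1,\dots,e_p$ of the tangent space, identified via $dh$ with a plane $\Pi\subset E$. The operators
$$a_i(\mu\otimes s)\coloneqq(e^i\w\mu)\otimes\gamma(e_i)s$$
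commute with each other and square to zero. Applying polynomials in the $a_i$ to $\Lambda^0=S$ thus gives an isomorphism
\begin{equation}\label{eq:ident}
R^k\otimes S\cong\Lambda^k.
\end{equation}
The element $L$ becomes the globally defined operator $\gamma(dh)\w$, so $dL=-Ld$. The splitting $R^k=R^k_+\oplus R^k_-$ is defined by $L$ alone. It therefore induces a smooth splitting $\Lambda^k=\Lambda^k_+\oplus\Lambda^k_-$ for $2k\leq p$, and we write $\alpha=\alpha_++\alpha_-$.

Extend $b$ to forms via the wedge product. For $\alpha\in\Lambda^{p-l}$ and $\beta\in\Lambda^l$, define
$$[\alpha,\beta]\vol\coloneqq(-1)^{l(l-1)/2}\,b(\alpha,\beta).$$
If instead $\deg\alpha=p-1-l$, then \eqref{eq:b} gives $b(a_i\alpha,\beta)=(-1)^lb(\alpha,a_i\beta)$. Together with Stokes' theorem, this yields
\begin{equation}\label{eq:stokes}
[a_i\alpha,\beta]=[\alpha,a_i\beta],\qquad \int_B[d\alpha,\beta]\vol=(-1)^p\int_B[\alpha,d\beta]\vol.
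\end{equation}
Since $[a_1\cdots a_ps,t]=(s,t)_\Pi$, under \eqref{eq:ident} we have
\begin{equation}\label{eq:pairing}
[f\otimes s,g\otimes t]=\ev(fg)\,(s,t)_\Pi.
\end{equation}
In particular the pairing is Hermitian. The form $Q_k(\alpha,\beta)\coloneqq(-1)^k[L^{p-2k}\alpha,\beta]$ on $\Lambda^k$ is positive definite on $\Lambda^k_+$ and negative definite on $\Lambda^k_-$, and these subbundles are orthogonal. We use the norm
$$|\alpha|^2\coloneqq Q_k(\alpha_+,\alpha_+)-Q_k(\alpha_-,\alpha_-).$$

\paragraph{The formula in arbitrary degree.}
Assume $m=p-2k\geq1$. Define a first order operator $A:\Omega^k_+\to\Omega^k_+$, and its symbol $\sigma(\xi)$ at a real covector $\xi$, by
\begin{align*}
Q_k(A\beta,\beta')&=(-1)^k[L^{m-1}d\beta,\beta'],\\
Q_k(\sigma(\xi)\beta,\beta')&=(-1)^k[L^{m-1}(\xi\w\beta),\beta'],
\end{align*}
for all $\beta'\in\Lambda^k_+$. If $m\geq2$, the first equation says that $Q_{k+1}(d\beta,L\beta')=Q_{k+1}(LA\beta,L\beta')$, and similarly for the second. By \eqref{eq:Liso},
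\begin{equation}\label{eq:minus}
(d\beta)_-=LA\beta,\qquad(\xi\w\beta)_-=L\sigma(\xi)\beta.
\end{equation}
Thus $A$ plays the role of the linearized associator. The following is the analogue of \eqref{eq:model}.

\begin{prop}\label{prop:secvar}
Assume $m\geq2$. Then, for $\beta\in\Omega^k_+$,
$$|d\beta|^2=Q_{k+1}(d\beta,d\beta)+2|A\beta|^2,$$
and the first term on the right integrates to zero. Likewise $|\xi\w\beta|^2=2|\sigma(\xi)\beta|^2$, and $A$ is elliptic.
\end{prop}
\begin{proof}
The formula follows from \eqref{eq:minus} and \eqref{eq:Liso}. The integral vanishes by \eqref{eq:stokes} and $dL=-Ld$.

For the symbol we may assume $\xi=e^1$. Checking on monomials, we find
\begin{equation}\label{eq:wedge}
e^1\w(f\otimes s)=(-1)^k\,a_1f\otimes\gamma(e_1)s,\qquad f\in R^k.
\end{equation}
Since $a_1^2=0$, the subspace $a_1R\otimes S$ is isotropic for all the forms $Q_l$. Hence $Q_{k+1}(\xi\w\beta,\xi\w\beta)=0$, which gives the second identity. If $\sigma(\xi)\beta=0$ then $\xi\w\beta=0$, so $\beta\in a_1R\otimes S$ and $Q_k(\beta,\beta)=0$. As $\beta\in\Lambda^k_+$, this forces $\beta=0$.
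\end{proof}

Up to now we have only used that $dh$ is closed. Its primitive $h$ provides a lower bound.

\begin{thm}\label{thm:gap}
Assume $m=p-2k\geq1$ and set $J\coloneqq\gamma(h)$. Then $A$ is formally skew-adjoint, $J$ is an isometry of $\Lambda^k_+$, and
$$\int_B|A\beta|^2\vol=\int_B\Big(\big|A\beta+\tfrac12J\beta\big|^2+\tfrac14|\beta|^2\Big)\vol$$
for all $\beta\in\Omega^k_+$. Furthermore $|\sigma(\xi)\beta|\leq\frac1m|\xi||\beta|$.
\end{thm}
\begin{proof}
By \eqref{eq:stokes} and $dL=-Ld$,
$$\int_B[L^{m-1}d\beta,\beta']\vol=(-1)^{p+m-1}\int_B[\beta,L^{m-1}d\beta']\vol.$$
Since $p+m$ is even, $A$ is skew-adjoint.

The condition $\la h,h\ra=-1$ implies $h\perp\Pi$. Hence $\gamma(h)$ is skew-adjoint and unitary on $S$, and $J$ anticommutes with each $a_i$. Under \eqref{eq:ident}, $J$ acts in degree $l$ as $(-1)^l\,\mathrm{Id}\otimes\gamma(h)$. It is thus an isometry of $\Lambda^k_+$, and \eqref{eq:pairing} gives $[J\alpha,\alpha']=(-1)^{p+1}[\alpha,J\alpha']$. It follows that
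$$[L^{m-1}Jd\beta,\beta]=[L^{m-1}d\beta,J\beta].$$
Now $d(J\beta)=L\beta+Jd\beta$, so
$$Q_k(AJ\beta,\beta)=|\beta|^2+Q_k(A\beta,J\beta).$$
Integrating and using skew-adjointness, we obtain
$$2\,\mathrm{Re}\int_BQ_k(A\beta,J\beta)\vol=-\int_B|\beta|^2\vol.$$
Expanding $|A\beta+\frac12J\beta|^2$ now proves the formula.

Finally, \eqref{eq:wedge} shows that $\sigma(e^1)=T\otimes\gamma(e_1)$, where $T$ is the symmetric endomorphism of $R^k_+$ defined by $Q_k(Tf,g)=\ev(L^{m-1}a_1fg)$. By Lemma \ref{l:bound} its norm is at most $1/m$.
\end{proof}

\section{Controlling the cohomology}\label{s:cohomology}
Theorem \ref{thm:gap} excludes non-zero closed forms in $\Omega^k_+$. We shall therefore look for a representative of each cohomology class in $\Omega^k_+$, rather than for a harmonic one. In view of Section \ref{s:convex}, we allow an additional twist $d_\theta\coloneqq d+\theta\w$, where $\theta$ is a closed real $1$-form.

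\begin{thm}\label{thm:vanishing}
Let $B^p$ have a normalized spacelike structure. Assume $\max_B|\theta|<\frac p2-k$. Then every $d_\theta$-closed form in $\Omega^k$ is $d_\theta$-exact. In particular $H^k(B,\mathcal S)=0$ for all $k<p/2$.
\end{thm}
\begin{proof}
For $0\leq l\leq k$ consider $A_\theta\coloneqq A+\sigma(\theta)$ on $\Omega^l_+$. This is the operator obtained by replacing $d$ with $d_\theta$ in the definition of $A$. By Theorem \ref{thm:gap}, $\|A\beta\|_{L^2}\geq\frac12\|\beta\|_{L^2}$, while $\sigma(\theta)$ has norm at most $\max|\theta|/(p-2l)<\frac12$. Hence both $A_\theta$ and its formal adjoint $-A+\sigma(\theta)^*$ are injective. For $l=k-1$ the operator is also elliptic, by Proposition \ref{prop:secvar}. Since $B$ is compact, it is then bijective on $\Omega^{k-1}_+$.

Let $\alpha\in\Omega^k$ satisfy $d_\theta\alpha=0$. If $k\geq1$, by \eqref{eq:Liso} we can solve
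$$LA_\theta\beta=\alpha_-,\qquad\beta\in\Omega^{k-1}_+.$$
If $k=0$ then $\alpha_-=0$ and we take $\beta=0$. By \eqref{eq:minus}, the form $\alpha-d_\theta\beta$ lies in $\Omega^k_+$. It is $d_\theta$-closed, so it belongs to the kernel of $A_\theta$. It thus vanishes.
\end{proof}

\paragraph{Removing the coefficients.}
Given a group $\Gamma$ and a matrix $D$ over $\C[\Gamma]$, let $\rk_\Gamma D$ be the von Neumann dimension of the closure of the image of $D$, acting on copies of $\ell^2(\Gamma)$. For finite $\Gamma$ this is the ordinary rank divided by $|\Gamma|$. Given a representation $\rho:\Gamma\to\mathrm{GL}(N,\C)$, let $D^\rho$ be obtained from $D$ by replacing each entry $\sum c_gg$ with the $N\times N$ block $\sum c_g\rho(g)g$.

We need the following two results. They hold for sofic groups; we state them for a finitely generated residually finite group $\Gamma$ and any matrix $D$ over $\C[\Gamma]$.
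\begin{enumerate}[(i)]
\item \emph{Approximation over $\C$} \cite{Jaikin}. If $\Gamma_1\supset\Gamma_2\supset\cdots$ are normal subgroups of finite index with trivial intersection, then $\rk_{\Gamma/\Gamma_i}D\to\rk_\Gamma D$.
\item \emph{Twisting} \cite{BJ}. For every $\rho:\Gamma\to\mathrm{GL}(N,\C)$, unitary or not, $\rk_\Gamma D^\rho=N\rk_\Gamma D$.
\end{enumerate}

\begin{thm}\label{thm:singer}
Let $B^p$ be a closed manifold with a spacelike structure. Then $B$ is aspherical and $b_k^{(2)}(B)=0$ for all $k\neq p/2$. If $p$ is even, then $(-1)^{p/2}\chi(B)\geq0$.
\end{thm}
\begin{proof}
By Lemma \ref{l:graph}, $B$ is aspherical and $\Gamma$ is linear, hence residually finite. Since $L^2$-Betti numbers are multiplicative under finite covers, Proposition \ref{prop:normalize} allows us to assume that the structure is normalized.

Triangulate $B$, with $c_k$ simplices of dimension $k$. For any $\Gamma$-module of coefficients, the coboundary maps are given by the same matrices $D_k$ over $\Z[\Gamma]$. In particular
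$$b_k^{(2)}(B)=c_k-\rk_\Gamma D_k-\rk_\Gamma D_{k-1}.$$
View $\rho$ as a representation on $S$, of dimension $N$. Choose subgroups $\Gamma_i$ as in (i) and set $B_i\coloneqq\tilde B/\Gamma_i$. By Shapiro's lemma, $H^k(B_i,\mathcal S)$ is the cohomology of $B$ with coefficients in $S\otimes\C[\Gamma/\Gamma_i]$. Thus
$$\frac{\dim H^k(B_i,\mathcal S)}{[\Gamma:\Gamma_i]}=Nc_k-\rk_{\Gamma/\Gamma_i}D_k^\rho-\rk_{\Gamma/\Gamma_i}D^\rho_{k-1}.$$
By (i) and (ii), the right hand side converges to $N\,b_k^{(2)}(B)$. For $k<p/2$ the left hand side is zero, by Theorem \ref{thm:vanishing} applied to $B_i$. The case $k>p/2$ follows from Poincar\'e duality, and the last statement from the $L^2$ Euler--Poincar\'e formula \cite[Theorem 1.35]{Lueck}.
\end{proof}

\begin{remark*}
The quadric $\la v,v\ra=-1$ in $\R^{p,q+1}$ is the double cover of the pseudo-hyperbolic space $\mathbb H^{p,q}$. Theorem \ref{thm:singer} thus applies to closed spacelike hypersurfaces of anti-de Sitter manifolds. It also applies to the compact quotients of maximal submanifolds associated in \cite{SST} with $\mathbb H^{p,q}$-convex cocompact groups whose boundary is a $(p-1)$-sphere.
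\end{remark*}

\section{Example: Gromov--Thurston manifolds}\label{s:GT}
By a \emph{wedge of angle} $\alpha\in(0,\pi)$ we mean a compact, possibly disconnected, hyperbolic manifold with corners whose boundary is the union of two totally geodesic walls. We require the walls to meet exactly along their common boundary, the corner, with constant interior angle $\alpha$.

\begin{definition}\label{def:GT}
A \emph{Gromov--Thurston manifold} is a closed connected manifold obtained from wedges $W_i$, $i\in\Z/N\Z$, of angles $\alpha_i$ with $\sum\alpha_i\geq2\pi$, as follows. All the corners are isometrically identified with one manifold $V$, and the second wall of $W_i$ is glued to the first wall of $W_{i+1}$ by an isometry which is the identity on $V$.
\end{definition}

For instance, let a closed hyperbolic manifold $M$ contain two separating totally geodesic hypersurfaces meeting at a constant angle along $V$. They cut $M$ into four wedges. For every $d\geq1$, the associated $d$-fold cyclic cover branched along $V$ consists of $4d$ wedges. Similarly, the definition includes the manifolds of \cite{GT} built from copies of a fundamental domain for a dihedral group of isometries.

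\begin{thm}\label{thm:GT}
Every Gromov--Thurston manifold $B^n$ satisfies the Singer conjecture.
\end{thm}
\begin{proof}
It suffices to find a spacelike structure. In the dihedral case one is provided by \cite{MST}. We give the construction in the present generality.
\begin{enumerate}[1.]
\item For $r\geq1$ set $\delta_i(r)\coloneqq2\arcsin(r^{-1}\sin(\alpha_i/2))\in(0,\pi)$. The sum $\sum\delta_i(r)$ is at least $2\pi$ at $r=1$ and tends to $0$ as $r\to\infty$. Fix $r$ so that it equals $2\pi$, and set
$$t_i\coloneqq\delta_1+\dots+\delta_i,\qquad v_i\coloneqq\big(r\cos t_i,\,r\sin t_i,\,\sqrt{r^2-1}\big)\in\R^{2,1}.$$
Then $\la v_i,v_i\ra=1$ and $\la v_{i-1},v_i\ra=1-2r^2\sin^2(\delta_i/2)=\cos\alpha_i$. The cone $C_i$ spanned by $v_{i-1},v_i$ is thus a sector of angle $\alpha_i$ in a positive definite plane. Let $\nu_i\in\R^{2,1}$ be the future unit normal of this plane. The union of the $C_i$ is the graph of a piecewise linear function on $\R^2$.

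\item Write $\R^{n,2}=U\oplus\R^{2,1}$, with $U=\R^{n-2,1}$. Set
$$Y_i\coloneqq\{(u,w)\in U\times C_i:\ \la u,u\ra+\la w,w\ra=-1,\ u\text{ future-pointing}\}.$$
This is a dihedral sector of angle $\alpha_i$ in the hyperboloid $\mathbb H^n\subset\nu_i^\perp$. The union $Y$ of the $Y_i$ is the graph of a continuous map $\R^{n-2}\times\R^2\to\R^2$. On each of finitely many closed sectors this map is smooth, and its differential has norm less than $1$ because $Y_i$ is spacelike. Its Lipschitz constant on any ball is therefore less than $1$.

\item Each $x\in B$ has a neighbourhood with an open embedding into $Y$ which maps $W_i$ isometrically into $Y_i$, respecting the two walls. Call this a chart. We claim that two charts differ, near $x$, by a unique $g\in\mathrm O(n,2)$ such that $g\nu_i=\nu_i$ whenever $x\in W_i$.

Uniqueness holds because open subsets of $Y_i$ span $\nu_i^\perp$. For existence, consider the stratum containing $x$: the interior of a wedge, the interior of a wall, or $V$. On this stratum the charts differ by a linear isometry of $\nu_i^\perp$, of $U\oplus\R v_i$, or of $U$, respectively. Extend it by the identity on the orthogonal complement. The resulting $g$ fixes the relevant $\nu_i$ and preserves the directions pointing from the stratum into each adjacent sector. A chart is determined near $x$ by its restriction to the stratum, so $g$ relates the two charts.

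\item By uniqueness, these elements $g$ are locally constant on overlaps and satisfy the cocycle condition. Continuation of one chart along paths thus gives a developing map $h:\tilde B\to\R^{n,2}$, equivariant under a homomorphism $\Gamma\to\mathrm O(n,2)$. Locally $h$ is a chart followed by a linear isometry, so by Step 2 it is a spacelike structure.
\end{enumerate}
We conclude by Theorem \ref{thm:singer}.
\end{proof}

\begin{remark*}
No arithmeticity or virtual specialness is needed, nor any bound on the normal injectivity radius of $V$. The walls, however, are needed for the folding. We make no claim about branched covers whose branch locus is not the corner of such a decomposition.
\end{remark*}

\section{Example: convex projective manifolds}\label{s:convex}
Set $V\coloneqq\R^{n+1}$. Let $\mathcal D\subset\mathbb P(V)$ be open and properly convex, i.e., convex and bounded in some affine chart. A closed \emph{convex projective manifold} is a quotient $M=\mathcal D/\Gamma$ by a group of projective transformations acting freely, properly discontinuously and cocompactly. We assume neither strict convexity nor irreducibility.

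Let $C\subset V$ be one of the two convex cones over $\mathcal D$. Each element of $\Gamma$ has a unique lift of determinant $\pm1$ preserving $C$. After passing to a double cover we may thus assume $\Gamma\subset\mathrm{SL}(V)$.

Here the spacelike structure lives on $M\times S^1$, whose $L^2$-Betti numbers vanish trivially. To obtain information about $M$ we use the twist in Theorem \ref{thm:vanishing}.

\begin{thm}\label{thm:convex}
Let $M^n=\mathcal D/\Gamma$ be a closed convex projective manifold, with $\Gamma\subset\mathrm{SL}(V)$ preserving $C$. Then
$$H^k(M,\Lambda^jV)=0\qquad\text{for }k<\min(j,\,n+1-j).$$
\end{thm}
\begin{proof}
Set $p\coloneqq n+1$. Recall the characteristic function $\varphi(x)\coloneqq\int_{C^*}e^{-\xi(x)}d\xi$ of $C$, where $C^*$ is the dual cone \cite{Vinberg}. It is smooth, $\Gamma$-invariant and homogeneous of degree $-p$, and $\log\varphi$ has positive definite Hessian. The function $t\coloneqq-\frac1p\log\varphi$ satisfies $t(e^sx)=t(x)+s$. Together with the projection to $\mathcal D$, it identifies $C$ with $\mathcal D\times\R$. Letting $1\in\Z$ act by $x\mapsto ex$, we obtain
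$$B\coloneqq C/(\Gamma\times\Z)\cong M\times S^1.$$

Endow $E\coloneqq V\oplus V^*$ with the quadratic form $(v,\xi)\mapsto-\xi(v)$, of signature $(p,p)$. Define
$$h:C\to E,\qquad h(x)\coloneqq(x,dt_x).$$
This map is equivariant for the natural action of $\Gamma\times\Z\subset\mathrm{GL}^+(V)$. Euler's identity $dt_x(x)=1$ gives $\la h,h\ra=-1$, and $g\coloneqq\la dh,dh\ra=-\mathrm{Hess}\,t$ is positive definite. Differentiating Euler's identity gives $g(x,\cdot)=dt$, so $|dt|^2=dt_x(x)=1$.

Take $S\coloneqq\Lambda^*V\otimes\C$, with $\gamma(v,\xi)\coloneqq v\w-\,\iota_\xi$. The action of $\mathrm{GL}^+(V)$ on $E$ has the standard lift to $G$, under which $a$ acts on $\Lambda^jV$ by $(\det a)^{-1/2}\Lambda^ja$. Indeed, the derivative of this action sends $v\otimes\xi$ to $\frac12[v\w,\iota_\xi]$, which lies in the Lie algebra of $G$. We thus have a normalized spacelike structure on $B$. On the summand $\Lambda^jV$, the group $\Gamma$ acts in the usual way and $1\in\Z$ acts by $e^c$, where $c\coloneqq j-p/2$.

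Now let $\alpha$ be a closed $\Gamma$-equivariant $k$-form on $\mathcal D$ with values in $\Lambda^jV$, and pull it back to $C$. Then $e^{ct}\alpha$ is $(\Gamma\times\Z)$-equivariant, so it defines an element of $\Omega^k$. It is $d_\theta$-closed for $\theta\coloneqq-c\,dt$. The hypothesis on $k$ says precisely that
$$|\theta|=|j-p/2|<p/2-k.$$
By Theorem \ref{thm:vanishing}, $e^{ct}\alpha=d_\theta\beta$ for some $\beta$. Take the real part of the $\Lambda^jV$-component and restrict to $\{t=0\}\cong\mathcal D$. This exhibits $\alpha$ as the differential of a $\Gamma$-equivariant form.
\end{proof}

\begin{cor}\label{cor:convex}
Every closed convex projective manifold $M^n$ satisfies the Singer conjecture. If $n$ is even, then $(-1)^{n/2}\chi(M)\geq0$.
\end{cor}
\begin{proof}
We may assume $\Gamma\subset\mathrm{SL}(V)$; in particular $\Gamma$ is residually finite. Choose $j\coloneqq\lceil n/2\rceil$. By Theorem \ref{thm:convex}, $H^k(M',\Lambda^jV\otimes\C)=0$ for every $k<n/2$ and every finite cover $M'$ of $M$. The proof of Theorem \ref{thm:singer} now applies, with $\Lambda^jV\otimes\C$ in place of $S$.
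\end{proof}

\begin{remark*}
Pairing a point of a cone with its dual point is a standard device in affine geometry, cf.~\cite{Hildebrand}. The metric $g$ is of Hessian type, and Theorem \ref{thm:convex} is close in spirit to Shima's vanishing theorems for Hessian manifolds \cite{Shima}. Our method does not decide whether $\chi(M)\neq0$ when $n$ is even and $\mathcal D$ is strictly convex.
\end{remark*}

\section{Example: right-angled Coxeter groups}\label{s:coxeter}
Let $K$ be a flag triangulation of $S^{p-1}$. The right-angled Coxeter group $W_K$ is generated by one involution for each vertex, with adjacent vertices giving commuting involutions. It acts properly and cocompactly on the Davis complex $\Sigma_K$, which is contractible \cite{Davis}. Here the Singer conjecture predicts $b_k^{(2)}(W_K)=0$ for $k\neq p/2$. Davis and Okun \cite{DO} proved this for $p\leq4$. Avramidi, Okun and Schreve \cite{AOS2} used suitably chosen edge subdivisions to obtain further cases, including the barycentric subdivision of the boundary of a simplex.

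Assume that $K$ is obtained from the boundary of the $p$-dimensional cross-polytope by an arbitrary sequence of edge subdivisions. Such complexes are flag. By Volodin \cite{Volodin}, they include the nerves of all flag nestohedra, in particular of all graph associahedra. We shall represent $W_K$ by reflections in $\R^{p,q}$, in the spirit of \cite{DGK,LM}.

The complex $K$ is realized by a complete simplicial fan in $\R^p$, with ray generators $u_v$: start from the coordinate orthants, and subdivide an edge $ab$ by inserting the ray through $u_a+u_b$. Let $\mathcal P$ be the space of continuous functions on $\R^p$ which are linear on each cone. It has a basis $(x_v)$ defined by $x_v(u_w)=\delta_{vw}$.

\begin{lem}\label{l:squares}
There exist $\epsilon>0$ and functions $\ell_1,\dots,\ell_q$ spanning $\mathcal P$ such that
$$|y|^2-\sum_i\ell_i(y)^2=\epsilon\sum_vx_v(y)^2,\qquad y\in\R^p.$$
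\end{lem}
\begin{proof}
Call an element of $\mathrm{Sym}^2\mathcal P$ positive if it is the sum of the squares of a spanning set. This is an open condition. We claim that some positive element $\Theta$ equals $|y|^2$ as a function on $\R^p$.

For the orthants, take $\Theta=\sum x_v^2$. Suppose $\Theta$ is given and we subdivide the edge $ab$. The new space of piecewise linear functions is $\mathcal P\oplus\R z$, where $z\coloneqq|x_a-x_b|$. For small $\eta>0$ the element
$$\big(\Theta-\eta(x_a-x_b)^2\big)+\eta z^2$$
is positive for the new space, and it defines the same function as $\Theta$. This proves the claim. The lemma follows because $\Theta-\epsilon\sum x_v^2$ is still positive for small $\epsilon$.
\end{proof}

\begin{thm}\label{thm:coxeter}
Let $K$ be an iterated edge subdivision of the boundary of the $p$-dimensional cross-polytope. Then $b_k^{(2)}(W_K)=0$ for all $k\neq p/2$.
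\end{thm}
\begin{proof}
Set $F(y)\coloneqq\epsilon^{-1/2}(y,\ell_1(y),\dots,\ell_q(y))\in\R^{p,q}$ and $e_v\coloneqq F(u_v)$, so that $F=\sum x_ve_v$. By Lemma \ref{l:squares}, $\la F,F\ra=\sum x_v^2$. The vectors $e_v$ belonging to any one simplex are thus orthonormal. In particular $Y\coloneqq F(\R^p)$ is a piecewise linear graph with spacelike faces, so its Lipschitz constant is less than $1$.

The affine reflections
$$r_v(z)\coloneqq z-2(\la z,e_v\ra-1)\,e_v$$
commute for adjacent vertices, so they define an isometric action of $W_K$ on $\R^{p,q}$. Since the $\ell_i$ span $\mathcal P$, the $e_v$ are linearly independent. There is therefore a point $o$ with $\la o,e_v\ra=1$ for all $v$. Taking $o$ as origin makes the action linear.

Recall that $\Sigma_K=(W_K\times D)/\sim$, where the chamber $D\coloneqq\{y:x_v(y)\leq1\text{ for all }v\}$ is a union of cubes, and its copies are glued along the mirrors $D\cap\{x_v=1\}$. On this mirror $\la F,e_v\ra=1$, so its image is fixed by $r_v$. Hence
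$$h([w,y])\coloneqq w\cdot F(y)$$
is well defined, continuous and equivariant.

Fix $y\in D$ and let $\tau\coloneqq\{v:x_v(y)=1\}$, a possibly empty simplex. Every cone containing $y$ contains the rays of $\tau$. Near $F(y)$, the reflection $r_v$ with $v\in\tau$ thus preserves $Y$: it replaces $x_v$ by $2-x_v$ and leaves the other coordinates unchanged. It follows that $h$ maps a neighbourhood of $[1,y]$ homeomorphically onto a neighbourhood of $F(y)$ in $Y$.

We conclude that $h-o$ is a spacelike structure on the closed manifold $\Sigma_K/\Gamma$, for any torsion-free subgroup $\Gamma\subset W_K$ of finite index. Theorem \ref{thm:singer} completes the proof.
\end{proof}

\end{document}
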